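\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\univ}[1]{\mathcal{U}(\lie{#1})}
\newcommand{\cent}[1]{\mathcal{Z}(\lie{#1})}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sM}{\mathscr{M}}
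\newcommand{\sN}{\mathscr{N}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\PIdeg}{\mathrm{PI.deg}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Density of continuous intertwining operators in the branching problem and automatic continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Van den Ban--Delorme [J. Funct. Anal., 1988] proved that a functional on a Harish-Chandra module which is invariant under a symmetric subgroup is automatically continuous.
Kitagawa asked whether the same holds in any branching problem of reductive Lie groups in which the multiplicity is finite.
We answer this question affirmatively, as a consequence of a theorem that needs no finiteness at all.
For any reductive subgroup, the continuous intertwining operators between Casselman--Wallach representations are dense in the intertwining operators between the underlying Harish-Chandra modules.
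Thus the smooth and the algebraic branching laws always have the same multiplicities.

We also show that the comparison map from algebraic homology to smooth homology is injective in every degree.
The proof constructs functionals from distributions on the complexified group and converts them into regularized integrals of matrix coefficients of the real group.
\end{abstract}

\section{Introduction}

A representation of a real reductive Lie group has an algebraic model and a smooth model, and each of them has its own branching problem.
Our main result says that the two problems have the same answer, for every representation and every reductive subgroup.

Let $G_\RR$ be a real reductive Lie group and $G'_\RR$ a reductive subgroup, with complexified maximal compact subgroups $K\supset K'$.
As in \cite{Ki21,Ki25}, we assume that $\lie{g}'$ is algebraic in $\lie{g}$ (see Subsection \ref{sub:setting}).
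For a Harish-Chandra module $V$, we write $V^\infty$ for its Casselman--Wallach globalization.
We start from the following result, in which $\PIdeg$ denotes the PI degree of an algebra.

\begin{fact}[Kitagawa \cite{Ki21}]\label{fact:Kitagawa}
There is a constant $C>0$ such that, for any irreducible $(\lie{g},K)$-module $V$ with annihilator $I$,
\begin{align*}
\PIdeg((\univ{g}/I)^{G'})&\leq \sup_W\dim\Hom_{G'_\RR}(V^\infty,W^\infty)\\
&\leq \sup_W\dim\Hom_{\lie{g}',K'}(V,W)\leq C\cdot\PIdeg((\univ{g}/I)^{G'}).
\end{align*}
Here $W$ runs over the irreducible $(\lie{g}',K')$-modules.
\end{fact}

Hence it does not matter in which category one asks whether the multiplicities are bounded.
This allowed Kitagawa \cite{Ki25} to work with $(\lie{g},K)$-modules alone when he deduced the sphericity of a flag variety from the boundedness.
Fact \ref{fact:Kitagawa} does not compare individual multiplicities, however.
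There is an injective restriction map
\begin{equation}\label{eq:restriction}
\Hom_{G'_\RR}(V^\infty,W^\infty)\hookrightarrow \Hom_{\lie{g}',K'}(V,W),
\end{equation}
and the introduction of \cite{Ki21} records the open problem whether it is bijective when the spaces are finite dimensional.

Statements of this type are called automatic continuity theorems.
The first one is Casselman's theorem for the nilradical of a minimal parabolic subgroup (see \cite{HT98}).
For a symmetric subgroup and a one-dimensional $W$, the bijectivity is due to van den Ban--Delorme \cite{BD88} (see also Brylinski--Delorme \cite{BrD92}).
Bao--Sun \cite{BS17} treated the theta correspondence for dual pairs without quaternionic factors of type I.
W.-W.\ Li \cite{Li22} raised the question for reductive spherical subgroups, in all homological degrees, and settled it for $\mathrm{SL}(2)$ and for admissible restrictions.
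Some hypothesis on the subgroup is needed, since algebraic Whittaker functionals need not be continuous \cite{GW80}.

The spaces in \eqref{eq:restriction} are infinite dimensional for most pairs $(G_\RR,G'_\RR)$.
The following theorem covers this case as well.
It will be proved in Subsection \ref{sub:branching}.

\begin{theorem}\label{thm:branching}
Let $V$ be a Harish-Chandra module of $G_\RR$ and $W$ one of $G'_\RR$.
\begin{enumerate}
\item For any $T\in\Hom_{\lie{g}',K'}(V,W)$ and any finite-dimensional subspace $V_0\subset V$, there is an element of $\Hom_{G'_\RR}(V^\infty,W^\infty)$ that agrees with $T$ on $V_0$.
\item One has $\dim\Hom_{G'_\RR}(V^\infty,W^\infty)=\dim\Hom_{\lie{g}',K'}(V,W)$ in $\NN\cup\{\infty\}$.
\item The map \eqref{eq:restriction} is bijective if and only if this dimension is finite.
\end{enumerate}
\end{theorem}

The third assertion solves Kitagawa's problem.
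The second one says that the middle inequality in Fact \ref{fact:Kitagawa} is an equality for each $W$ separately.
It also shows that the existence of a non-zero continuous intertwining operator is a purely algebraic condition.
As an application, the smooth full theta lift is the globalization of the algebraic one, for classical and exceptional dual pairs alike (Corollary \ref{cor:theta}).

Theorem \ref{thm:branching} is the case of degree zero of a result on homology.
Let $H_\RR$ be a reductive subgroup of $G_\RR$.
The relative Lie algebra homology of $V^\infty$ is computed by a complex of Fr\'echet spaces.
We write $\overline{H}_i$ for the quotient of the cycles by the \emph{closure} of the boundaries.

\begin{theorem}\label{thm:main}
For any Harish-Chandra module $V$ of $G_\RR$ and any $i\in\NN$, the natural map
\[
H_i(\lie{h},K_H;V)\longrightarrow \overline{H}_i(\lie{h},K_H;V^\infty)
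\]
is injective.
\end{theorem}

In particular, the comparison maps of \cite{Li22} are always injective, with no assumption of sphericity.
We do not prove that the boundaries are closed, and we make no claim about the image for $i>0$.

We shall outline the proof.
We have to produce enough continuous cocycles.
After localization, $H_i(\lie{h},K_H;V)$ embeds in the direct image of a regular holonomic $\sD$-module along the complex variety $H/K_H$.
This description of Zuckerman functors goes back to \cite{MP98}, and it is the basis of \cite{Ki23}.
By Kashiwara's Hermitian duality \cite{Ka87}, any non-zero class is detected by a regularized integral of distributions over $H/K_H$.
Such distribution-valued pairings were used by Beilinson--Bernstein \cite{BB93} and Schmid--Vilonen \cite{SV11} to study invariant Hermitian forms.
A priori, the integral has nothing to do with the topology of $V^\infty$.
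The point of this article is that it does: by an identity of the type found by Flensted-Jensen \cite{FJ78}, its integrand is built from matrix coefficients of the \emph{real} group.
The continuity then follows from the theory of complex powers \cite{At70,BG69}.

\subsection*{Notation and convention}

Algebraic varieties and algebraic groups are over $\CC$ unless otherwise stated.
Real forms and their subgroups carry the subscript $\RR$, and we drop it to indicate the complexification.
We write $\cent{g}$ for the center of $\univ{g}$.
A Harish-Chandra module is a $(\lie{g},K)$-module of finite length, and $V^\vee$ is its $K$-finite dual.
We refer to \cite{Wa,BK14} for the globalization $(\pi,V^\infty)$, and to \cite{HTT08} for $\sD$-modules.

For a smooth affine variety $X$, we denote by $\cO(X)$ and $D(X)$ the algebras of regular functions and of algebraic differential operators.
Regarding $X$ as a real algebraic manifold, we write $\cS(X)$ for its Schwartz space and $\cS'(X)$ for the space of tempered generalized functions \cite{AG08}.
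The algebra $D(X)$ acts on $\cS'(X)$ by holomorphic differential operators.
Its complex conjugate $\overline{D(X)}$ acts by antiholomorphic ones, and the two actions commute.

\section{Distribution solutions of holonomic modules}

In this section, we collect the analytic tools.
No representation theory appears here.

\subsection{Hermitian duality}

Let $X$ be a smooth quasi-projective variety and $\sM$ a regular holonomic algebraic $\sD_X$-module.
For an affine open subset $X'\subset X$, set
\[
C(\sM)(X'):=\Hom_{D(X')}(\sM(X'),\cS'(X')).
\]
This is a $\overline{D(X')}$-module.

\begin{fact}[Kashiwara \cite{Ka87}]\label{fact:duality}
$C(\sM)$ is a regular holonomic module on the complex conjugate variety of $X$.
The functor $C$ is exact, and the evaluation map $\sM\to C(C(\sM))$ is an isomorphism.
\end{fact}

In \cite{Ka87}, this is stated on a complex manifold for the sheaf $\mathcal{H}om_{\sD}(\sM,\mathfrak{Db})$, where $\mathfrak{Db}$ is the sheaf of distributions.
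To obtain the above form, extend $\sM$ to a smooth projective compactification of $X$.
The complement of $X'$ is a divisor, with local equation $t$ say, and the sheaf of distributions tempered along it is $\mathfrak{Db}[\bar t^{-1}]$.
Hence $C(\sM)(X')$ consists of the global sections of Kashiwara's sheaf with poles along this divisor.
By GAGA, these are its algebraic sections over $X'$.

\begin{lemma}\label{lem:separate}
Suppose that $X$ is affine.
If a $\overline{D(X)}$-submodule $C'\subset C(\sM)(X)$ separates the points of $\sM(X)$, then $C'=C(\sM)(X)$.
\end{lemma}

\begin{proof}
By Fact \ref{fact:duality}, the dual of $C(\sM)(X)/C'$ is the common kernel of $C'$ in $\sM(X)$.
This kernel is zero, and hence so is the quotient.
\end{proof}

The duality commutes with proper direct images.
We need the following case.

\begin{fact}[{\cite{Ka87}, \cite[Chapter 12]{Mo15}}]\label{fact:direct}
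Let $P$ be a smooth projective variety of dimension $d$, $X$ a smooth affine variety and $\sM$ a regular holonomic module on $P\times X$.
Then integration over $P$ gives a non-degenerate pairing
\[
\mathbb{H}^j(P\times X,\Omega_P^\bullet\otimes\sM)\times
\mathbb{H}^{2d-j}(P\times X,\overline{\Omega}{}_P^\bullet\otimes C(\sM))\longrightarrow\cS'(X)
\]
between the relative de Rham cohomologies.
\end{fact}

\begin{corollary}\label{cor:detect}
In the setting of Fact \ref{fact:direct}, fix a finite affine open cover of $P$ that is closed under intersections.
Let $\omega\in\Gamma(P\times X,\Omega^j_P\otimes\sM)$ be a closed form with non-zero class.
Then there are finitely many members $P_l$ of the cover, elements $c_l\in C(\sM)(P_l\times X)$ and compactly supported smooth forms $\eta_l$ on $P_l$ such that the map
\[
\Lambda\colon\Gamma(P\times X,\Omega^j_P\otimes\sM)\to\cS'(X),\qquad
\Lambda(\alpha):=\sum_l\int_P\eta_l\wedge c_l(\alpha),
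\]
vanishes on exact forms and $\Lambda(\omega)\neq0$.
\end{corollary}

\begin{proof}
Take a class that pairs non-trivially with $\omega$, and represent it by a \v{C}ech--de Rham cocycle.
A smooth partition of unity on $P$ turns the cocycle into a closed smooth form $\sum_l\eta_l\otimes c_l$ with coefficients in $C(\sM)$.
The pairing with this form is $\Lambda$, and it kills exact forms by Stokes' theorem.
\end{proof}

\subsection{Extension across a divisor}

Let $X$ be a smooth affine variety and $t\in\cO(X)$.
Put $X^\circ:=\{t\neq0\}$ and let $\iota\colon X^\circ\to X$ be the inclusion.
Let $\sN$ be a regular holonomic module on $X^\circ$, and set
\[
M:=\sN(X^\circ)=(\iota_*\sN)(X),\qquad C^\circ:=C(\sN)(X^\circ).
\]
We shall express $C(\iota_*\sN)$ in terms of $C^\circ$.
Arguments of this kind appear in \cite{BaKa86}.

Let $c\in C^\circ$ and $n\in M$.
Since $c(n)$ is tempered on $X^\circ$, the product $|t|^{2s}c(n)$ is an element of $\cS'(X)$ for $\Re s\gg0$, and it is holomorphic in $s$.
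Multiplying $c(n)$ by a high power of $t$ or $\bar t$ enlarges the half-plane of holomorphy as much as we like.
The assignment $nt^s\mapsto|t|^{2s}c(n)$ is $D(X)[s]$-linear on $M[s]t^s$, because holomorphic vector fields kill $\bar t^s$.
By \cite{Be72}, there are a non-zero polynomial $b$ and $Q(s)\in D(X)[s]$ such that
\begin{equation}\label{eq:bfunction}
b(s)\,nt^s=Q(s)\,(tn)t^s.
\end{equation}
Iterating \eqref{eq:bfunction}, we see that $|t|^{2s}c(n)$ extends meromorphically to $s\in\CC$.

\begin{lemma}\label{lem:extension}
For any $c\in C(\iota_*\sN)(X)$, there are finitely many $c_e\in C^\circ$ with the following property.
For every $n\in M$, the family $\sum_{e\geq0}s^e|t|^{2s}c_e(n)$ is regular at $s=0$, and its value there is $c(n)$.
\end{lemma}

\begin{proof}
Call $c(s)\in C^\circ[s]$ \emph{regular} if $|t|^{2s}c(s)(n)$ is regular at $s=0$ for every $n\in M$.
Let $C'$ be the set of the maps $M\to\cS'(X)$ obtained by evaluating regular elements at $s=0$.
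For an algebraic vector field $\partial$ on $X$, we have
\begin{align*}
\partial\bigl(|t|^{2s}c(s)(n)\bigr)&=|t|^{2s}c(s)(\partial n)+s\,|t|^{2s}c(s)(t^{-1}\partial(t)n),\\
\bar\partial\bigl(|t|^{2s}c(s)(n)\bigr)&=|t|^{2s}\bigl(\bar\partial c(s)+s\,\overline{t^{-1}\partial(t)}\,c(s)\bigr)(n).
\end{align*}
The first formula shows that the elements of $C'$ are $D(X)$-linear.
The second one shows that $C'$ is a $\overline{D(X)}$-submodule of $C(\iota_*\sN)(X)$.

We claim that, for any $c^\circ\in C^\circ$, the element $\bar t^Nc^\circ$ is regular for large $N$.
Take generators $n_1,\ldots,n_r$ of $M$ over $D(X^\circ)$.
Their $b$-functions have finitely many roots.
Hence \eqref{eq:bfunction} gives an integer $k$ such that the elements $(t^{-k}n_i)t^s$ generate $M[s]t^s$ over $D(X)[s]$, after inverting the polynomials in $s$ that do not vanish at $0$.
For large $N$, the finitely many families $|t|^{2s}\bar t^Nc^\circ(t^{-k}n_i)$ are holomorphic on $\Re s>-1$.
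This proves the claim.

By the claim, if $n\in M$ is killed by $C'$, then $c^\circ(n)=0$ on $X^\circ$ for every $c^\circ\in C^\circ$.
Then $n=0$ by Fact \ref{fact:duality}.
Lemma \ref{lem:separate} now gives $C'=C(\iota_*\sN)(X)$.
\end{proof}

\subsection{Complex powers}

Let $Z$ be a non-singular real algebraic manifold, $\tau\geq0$ a regular function on $Z$, and $Z^\circ:=\{\tau>0\}$.
Semialgebraic functions are not assumed to be continuous.

\begin{definition}
A function on $Z^\circ$ is \emph{of power type} if it is a linear combination of functions
\[
r\prod_jf_j^{\mu_j}(\log f_j)^{e_j}\qquad(\mu_j\in\CC,\ e_j\in\NN),
\]
where $r$ and $f_j>0$ are semialgebraic, and $r$, $f_j$, $f_j^{-1}$ are locally bounded on $Z^\circ$.
\end{definition}

The next lemma is a variant of the theorem of Atiyah \cite{At70} and Bernstein--Gelfand \cite{BG69}.

\begin{lemma}\label{lem:powers}
Let $F$ be of power type, and let $\psi$ run over the smooth densities on $Z$ supported in a fixed compact set.
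Then $\int_{Z^\circ}\tau^sF\psi$ converges absolutely for $\Re s\gg0$ and extends meromorphically to $\CC$.
Each Laurent coefficient is continuous in $\psi$.
\end{lemma}

\begin{proof}
We may assume that $F$ is a single product with $r$ real.
Up to a null set, $Z^\circ$ is a finite disjoint union of open semialgebraic sets on each of which the $f_j$ are Nash and $r$ is either zero or a nowhere vanishing Nash function.
It is enough to integrate over one such set $Z'$ on which $r\neq0$.

Apply resolution of singularities to the Zariski closure of the graph of $(r,(f_j))|_{Z'}$ in the product of $Z$ with projective lines.
We obtain a proper analytic map $\widetilde Z\to Z$ and an open subset $\widetilde Z'$ that is mapped isomorphically onto a subset of full measure in $Z'$.
In suitable local coordinates $x_i$, the set $\widetilde Z'$ is a union of orthants, and each of $\tau,r,f_j$ is a Laurent monomial times a unit.
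Suppose that $x_i$ does not divide $\tau$.
By the local boundedness, $x_i$ does not occur in any $f_j$, and its exponent in $r$ is non-negative.

Using a partition of unity, we are reduced to integrals over an orthant of
\[
\prod_ix_i^{m_is+\nu_i}(\log x_i)^{k_i}\cdot\psi'(x,s).
\]
Here $\psi'$ is smooth with compact support in $x$, entire in $s$, and depends continuously on $\psi$.
Moreover $m_i\geq0$, and $m_i=0$ implies $\nu_i\in\NN$ and $k_i=0$.
The assertions follow by integration by parts in the variables with $m_i>0$.
\end{proof}

\section{Distributions on the complexified group}

In this section, we realize a Harish-Chandra module in distributions on the complex group $G$.
We then relate these distributions to matrix coefficients of $G_\RR$.

\subsection{Setting}\label{sub:setting}

Let $G$ be a connected reductive algebraic group, $G_c$ a maximal compact subgroup, and $\theta$ an involution of $G$ preserving $G_c$.
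Let $\lie{g}=\lie{k}\oplus\lie{p}$ be the eigenspace decomposition for $\theta$, and set
\[
\lie{k}_\RR:=\lie{k}\cap\lie{g}_c,\qquad \lie{p}_\RR:=\lie{p}\cap\sqrt{-1}\lie{g}_c,\qquad \lie{g}_\RR:=\lie{k}_\RR\oplus\lie{p}_\RR.
\]
By a \emph{real reductive Lie group} we mean a Lie group $G_\RR=K_\RR\exp(\lie{p}_\RR)$, where $K_\RR$ is a maximal compact subgroup with Lie algebra $\lie{k}_\RR$, whose identity component is a finite cover of the analytic subgroup of $G$ with Lie algebra $\lie{g}_\RR$.
We identify $\exp(\lie{p}_\RR)$ with its image in $G$, which is a semialgebraic set.

By a \emph{reductive subgroup} we mean a closed subgroup
\[
H_\RR=K_{H,\RR}\exp(\lie{p}_{H,\RR}),\qquad K_{H,\RR}=H_\RR\cap K_\RR,\quad \lie{p}_{H,\RR}=\lie{h}_\RR\cap\lie{p}_\RR,
\]
such that $\lie{h}$ is the Lie algebra of a connected algebraic subgroup $H\subset G$.
Then $H$ is reductive, and $H_c:=H\cap G_c$ is a maximal compact subgroup of $H$.

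In the rest of this section, $G_\RR$ is connected.
Thus we have a homomorphism $K\to G$ with finite kernel.

The group $G$ acts on $\cS(G)$ and $\cS'(G)$ by left translation, $(x\cdot\phi)(g)=\phi(x^{-1}g)$.
We pair the two spaces by a Haar measure.
For $X\in\lie{g}$, the derivative of the action of $\exp(tX)$, $t\in\RR$, is $L_X+\overline{L_X}$, where $L_X$ is a holomorphic vector field depending complex linearly on $X$.

\begin{lemma}\label{lem:test}
Let $T\in\cS'(G)$ be non-zero.
Then $\langle\bar pT,\phi\rangle\neq0$ for some $p\in\cO(G)$ and some $G_c$-invariant $\phi\in\cS(G)$.
\end{lemma}

\begin{proof}
The $G_c$-finite vectors are dense in $\cS(G)$.
Any of them is a sum of components of Schwartz maps $f\colon G\to F$ with $f(ug)=\rho(u)f(g)$ for $u\in G_c$, where $(\rho,F)$ is a finite-dimensional representation of $G_c$.
Extend $\rho$ antiholomorphically to $G$.
Then $g\mapsto\rho(g)^{-1}f(g)$ is a $G_c$-invariant Schwartz map.
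Hence the $G_c$-finite vectors are sums of products $\bar p\phi$ as in the statement.
\end{proof}

\subsection{Localization}

Fix a Borel subgroup $B\subset G$.
Let $\lie{n}$ be the nilradical of $\lie{b}$, and put $\lie{t}:=\lie{b}/\lie{n}$.
For a $\lie{g}$-module $N$, we view $\cO(G)\otimes N$ as a space of functions $G\to N$.
It is a $D(G)$-module by $L_X(f\otimes v)=L_Xf\otimes v+f\otimes Xv$.
The functions
\[
g\mapsto(\Ad(g)Y)F(g)\qquad(Y\in\lie{n},\ F\in\cO(G)\otimes N)
\]
span a $D(G)$-submodule.
We denote the quotient by $\cL(N)$.
The functor $\cL$ is right exact.

Let $\widetilde\sD$ be the universal sheaf of twisted differential operators on $G/B$, whose center is $S(\lie{t})$ \cite{BB93}.
Then $\cL(N)$ is the space of sections of the pull-back of $\widetilde\sD\otimes_{\univ{g}}N$ to $G$.

\begin{lemma}\label{lem:injective}
If $N$ is annihilated by an ideal $J\subset\cent{g}$ of finite codimension, then the map $N\to\cL(N)$, $v\mapsto1\otimes v$, is injective.
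\end{lemma}

\begin{proof}
We may assume that $\cent{g}/J$ is local.
Let $\lambda\in\lie{t}^*$ be a dominant weight over its maximal ideal, and $R$ the localization of $S(\lie{t})/JS(\lie{t})$ at $\lambda$.
Set $\sD_R:=\widetilde\sD\otimes_{S(\lie{t})}R$.
By \cite{BB81} and the filtration by powers of the maximal ideal of $R$, the functor $\Gamma$ is exact on quasi-coherent $\sD_R$-modules, and $\Gamma(\sD_R)=\univ{g}\otimes_{\cent{g}}R$.
A free presentation of $N$ over $\univ{g}/J\univ{g}$ then gives
\[
\Gamma(\sD_R\otimes_{\univ{g}}N)=R\otimes_{\cent{g}/J}N.
\]
Since $R$ is a free $\cent{g}/J$-module with a basis containing $1$, the module $N$ injects into this space.
Hence it injects into $\Gamma(\widetilde\sD\otimes_{\univ{g}}N)$.
The pull-back along $G\to G/B$ is injective on sections, by faithful flatness.
\end{proof}

Let $V$ be a Harish-Chandra module and $\sV$ the $\sD_G$-module with $\sV(G)=\cL(V)$.
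It is $K$-equivariant for left translation.
It has a finite filtration by pull-backs of coherent $K$-equivariant twisted $\sD$-modules on $G/B$.
As $K$ has finitely many orbits on $G/B$, the module $\sV$ is regular holonomic (see \cite{Ka89} and \cite[Theorem 11.6.1]{HTT08}).

The group $K_\RR$ acts on $C(\sV)(G)$ by $(k\cdot w)(x)=k\cdot w(k^{-1}x)$.
Let $\cW$ be the subspace of $K_\RR$-finite vectors.

\begin{lemma}\label{lem:W}
$\cW$ is a $\overline{D(G)}$-submodule that separates the points of $\cL(V)$.
\end{lemma}

\begin{proof}
The first assertion holds because $K_\RR$ acts locally finitely on $\overline{D(G)}$.
Let $0\neq x\in\cL(V)$.
By Fact \ref{fact:duality}, there is $w\in C(\sV)(G)$ with $w(x)\neq0$.
The map $k\mapsto(k\cdot w)(x)\in\cS'(G)$ is continuous and non-zero.
Hence some matrix coefficient $\chi$ of $K_\RR$ satisfies $\int\chi(k)(k\cdot w)(x)\,dk\neq0$.
The element $\int\chi(k)\,k\cdot w\,dk$ belongs to $\cW$.
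\end{proof}

\subsection{Complex group versus real group}

For $w\in\cW$ and $v\in V$, we write $w(v)$ for $w(1\otimes v)$.
Then $w(Xv)=L_Xw(v)$ for $X\in\lie{g}$.
The following proposition is modeled on the relation between spherical functions of $G_\RR$ and of $G$ in \cite{FJ78}.

\begin{proposition}\label{prop:FJ}
Let $w\in\cW$, and let $\phi\in\cS(G)$ be $G_c$-invariant.
Put $\ell(v):=\langle w(v),\phi\rangle$.
Then $\ell\in V^\vee$, and
\[
\langle w(v),(ua)^{-1}\cdot\phi\rangle=\ell(\pi(a^2)v)\qquad(v\in V,\ u\in G_c,\ a\in\exp(\lie{p}_\RR)).
\]
\end{proposition}

\begin{proof}
The image of $K_\RR$ lies in $G_c$ and hence fixes $\phi$.
So $\ell(k^{-1}v)=\langle(k\cdot w)(v),\phi\rangle$ for $k\in K_\RR$, which shows $\ell\in V^\vee$.
In particular, $\ell$ is continuous on $V^\infty$.
For the formula, we may assume $u=e$.

Let $Y\in\sqrt{-1}\lie{g}_c$.
Since $\sqrt{-1}Y\in\lie{g}_c$ kills $\phi$, we have
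\begin{equation}\label{eq:hol}
L_Y\phi=\overline{L_Y}\phi.
\end{equation}
Set $f_v(g):=\langle w(v),g\cdot\phi\rangle$, a smooth function on $G/G_c$.
Let $\{Y_j\}$ be an orthonormal basis of $\sqrt{-1}\lie{g}_c$ for a $G_c$-invariant inner product, and $\Omega:=\sum_jY_j^2\in\cent{g}$.
By \eqref{eq:hol}, the Laplacian $\Delta$ of $G/G_c$ satisfies
\[
\Delta f_v(g)=\Bigl\langle w(v),g\cdot\sum_j(L_{Y_j}+\overline{L_{Y_j}})^2\phi\Bigr\rangle
=4\langle w(v),g\cdot L_\Omega\phi\rangle=4f_{\Omega v}(g).
\]
Hence $f_v$ is killed by a non-zero polynomial in $\Delta$, and is real analytic by elliptic regularity.

Now let $Y\in\lie{p}_\RR$.
By \eqref{eq:hol} again,
\[
\frac{d}{dt}f_v(e^{-tY})=-2\langle w(v),L_Y(e^{-tY}\cdot\phi)\rangle=2f_{Yv}(e^{-tY}).
\]
So the $k$-th derivative of $f_v(e^{-tY})$ at $t=0$ is $2^k\ell(Y^kv)$.
The function $\ell(\pi(e^{2tY})v)$ is a $K$-finite matrix coefficient, hence real analytic, and it has the same derivatives.
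Therefore the two functions coincide on $\RR$.
\end{proof}

\subsection{Regularized integrals of matrix coefficients}

\begin{proposition}\label{prop:regularized}
Let $X$ be a smooth affine variety, $t\in\cO(X)$ and $X^\circ:=\{t\neq0\}$.
Let $r\colon X^\circ\to\CC$ and $a\colon X^\circ\to\exp(\lie{p}_\RR)$ be semialgebraic and locally bounded.
Let $\eta$ be a compactly supported smooth density on $X$, and $\ell\in V^\vee$.
Then, for $v\in V^\infty$, the integral
\[
\int_{X^\circ}|t(x)|^{2s}\,r(x)\,\ell(\pi(a(x)^2)v)\,\eta(x)
\]
converges absolutely for $\Re s\gg0$ and extends meromorphically to $\CC$.
Each Laurent coefficient is a continuous functional of $v\in V^\infty$.
\end{proposition}

\begin{proof}
By Casselman's subrepresentation theorem, $V$ embeds in the representation induced from a finite-dimensional module $E$ of a minimal parabolic subgroup $M_\RR A_\RR N_\RR$.
Here $E$ need not be semisimple, and $N_\RR$ acts unipotently.
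The embedding extends to a continuous map $V^\infty\to C^\infty(K_\RR,E)$ \cite{Wa}.
Extend $\ell$ to a $K$-finite vector $\lambda\colon G_\RR\to E^*$ of the dual induced representation.
Then we have
\[
\ell(\pi(g)v)=\int_{K_\RR}\langle v(k),\lambda(gk)\rangle\,dk.
\]

Let $a^2k=\kappa bn$ be the Iwasawa decomposition, for $(a,k)\in\exp(\lie{p}_\RR)\times K_\RR$.
The components $\kappa$, $b$, $n$ are continuous semialgebraic functions of $(a,k)$.
For $\kappa$, we use that $K_\RR$ is a real algebraic group which is a finite cover of its image in $G$.
The coordinates of $\lambda(\kappa bn)$ are sums of products of regular functions of $\kappa$ and $n$, characters of $b$, and polynomials in $\log b$.
Hence the coordinates of $r(x)\lambda(a(x)^2k)$ are of power type on $X^\circ\times K_\RR$.
Apply Lemma \ref{lem:powers} with $Z=X\times K_\RR$ and $\tau=|t|^2$, taking for $\psi$ the coordinates of $\eta(x)v(k)\,dk$.
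\end{proof}

\section{Comparison theorem}

In this section, we prove Theorem \ref{thm:main} and apply it to the branching problem.

\subsection{Cohomology as a direct image}\label{sub:direct}

For $E=V$ or $E=V^\infty$, the homology in Theorem \ref{thm:main} is that of the complex $(\bigwedge^\bullet\lie{p}_H\otimes E)^{K_{H,\RR}}$.
We first make two reductions.

This complex consists of the invariants of a finite group in the corresponding complex for the identity component of $H_\RR$.
By averaging, we may assume that $H_\RR$ is connected.
Then we may also assume that $G_\RR$ is connected, since restriction to the identity component commutes with globalization.

The kernel of $K_H\to H$ is a finite central subgroup of $G_\RR$.
The complexes involve only the direct summand of $V$ on which it acts trivially.
So we may assume that it acts trivially on $V$, and we replace $K_H$ by its image in $H$.

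Set $d:=\dim\lie{p}_H$ and
\[
A^j(E):=\Hom_{K_{H,\RR}}\Bigl(\bigwedge\nolimits^j\lie{p}_H,E\Bigr).
\]
Poincar\'e duality identifies the chain complex in degree $i$ with the cochain complex $A^\bullet(E)$ in degree $d-i$.
The subspace $A^j(V)$ is dense in the Fr\'echet space $A^j(V^\infty)$, and the differential is continuous.
Hence Theorem \ref{thm:main} follows from the next proposition.

\begin{proposition}\label{prop:cocycle}
Let $\omega\in A^j(V)$ be a cocycle which is not a coboundary.
Then there is a continuous functional $\xi$ on $A^j(V^\infty)$ that vanishes on the coboundaries in $A^j(V)$ and satisfies $\xi(\omega)\neq0$.
\end{proposition}

Let $Y:=H/K_H$, a smooth affine variety of dimension $d$, and let $q\colon H\to Y$ be the projection.
The $(\lie{h},K_H)$-module $V$ defines a flat connection on $Y$.
Its algebraic de Rham complex is
\[
\Omega^\bullet(V):=\Bigl(\cO(H)\otimes\bigwedge\nolimits^\bullet\lie{p}_H^*\otimes V\Bigr)^{K_H}.
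\]
It is a complex of $\lie{g}$-modules for the action $(XF)(h)=(\Ad(h)^{-1}X)F(h)$.
The subcomplex of invariants under left translation by $H$ is $A^\bullet(V)$.
It is a direct summand, as $H$ is reductive.

Define $m\colon H\times G\to G$ by $m(h,g):=h^{-1}g$.
Since $\sV$ is $K_H$-equivariant, $m^*\sV$ descends to a regular holonomic module $\sN$ on $Y\times G$.

\begin{lemma}\label{lem:direct}
There is an isomorphism of complexes $\cL(\Omega^\bullet(V))\simeq\Gamma(Y\times G,\Omega_Y^\bullet\otimes\sN)$.
The resulting map $A^\bullet(V)\to\Gamma(Y\times G,\Omega_Y^\bullet\otimes\sN)$ is injective on cohomology.
\end{lemma}

\begin{proof}
The global sections of $m^*\sV$ are the regular functions $F\colon H\times G\to V$, modulo the span of the functions $(\Ad(h^{-1}g)X)F(h,g)$ with $X\in\lie{n}$.
This is also $\cL(\cO(H)\otimes V)$.
The left invariant vector field on $H$ attached to $X\in\lie{h}$ is mapped by $m$ to $L_X$.
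Hence it acts on $F$ as the sum of the derivative in $h$ and the action of $X$ on $V$.
This is the connection defining $\Omega^\bullet(V)$.
Tensoring with $\bigwedge^\bullet\lie{p}_H^*$ and taking $K_H$-invariants, we obtain the isomorphism.

Suppose that $\omega\in A^j(V)$ is not a coboundary.
Then it is non-zero in the $\lie{g}$-module $N:=\Omega^j(V)/d\Omega^{j-1}(V)$, which is killed by the annihilator of $V$ in $\cent{g}$.
By Lemma \ref{lem:injective}, it is non-zero in $\cL(N)$.
By right exactness, $\cL(N)=\cL(\Omega^j(V))/d\cL(\Omega^{j-1}(V))$.
\end{proof}

We use the same letter for an element of $A^j(V)$ and for the form that it defines on $Y\times G$.

\subsection{Continuity}

By Mostow's theorem \cite{Mos55}, multiplication gives a homeomorphism
\[
H_c\times\exp(\lie{p}_{H,\RR})\times\exp(\sqrt{-1}\lie{k}_{H,\RR})\longrightarrow H.
\]
Hence the map $H_c\times\exp(\lie{p}_{H,\RR})\to Y$, $(u,a)\mapsto q(ua)$, is surjective, proper and semialgebraic.
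Fix a semialgebraic section $y\mapsto(u(y),a(y))$ of this map.
It need not be continuous, but it is locally bounded by the properness.

\begin{lemma}\label{lem:interior}
Let $Y'\subset Y$ be an affine open subset, and $\partial_1,\ldots,\partial_j$ algebraic vector fields on $Y'$.
Let $c\in C(\sN)(Y'\times G)$, and let $\phi\in\cS(G)$ be $G_c$-invariant.
Then, for $\alpha\in A^j(V)$, the generalized function $\langle c(\alpha(\partial_1,\ldots,\partial_j)),\phi\rangle$ on $Y'$ is smooth and equals a finite sum
\[
\sum_\nu r_\nu(y)\,\ell_\nu\bigl(\pi(a(y)^2)\alpha(z_\nu)\bigr).
\]
Here $\ell_\nu\in V^\vee$, $z_\nu\in\bigwedge^j\lie{p}_H$, and the $r_\nu$ are locally bounded semialgebraic functions on $Y'$.
These data do not depend on $\alpha$.
\end{lemma}

\begin{proof}
The variety $H':=q^{-1}(Y')$ is affine.
In the coordinates $(h,h^{-1}g)$ on $H'\times G$, the module $m^*\sV$ is $\cO_{H'}\boxtimes\sV$.
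By Lemma \ref{lem:W}, the maps $\overline{f(h)}\,m^*w$ with $f\in\cO(H')$ and $w\in\cW$ span a submodule of $C(m^*\sV)(H'\times G)$ that separates points.
By Lemma \ref{lem:separate}, they span the whole module.
The pull-back of a tempered generalized function by an algebraic submersion is tempered.
Therefore the pull-back of $c$ to $H'\times G$ is a finite sum $\sum_i\overline{f_i(h)}\,m^*w_i$.

Left translation by $h$ identifies $\lie{p}_H$ with the tangent space of $Y$ at $q(h)$.
Thus $\partial_1\wedge\cdots\wedge\partial_j$ corresponds to $\sum_zb_z(h)z$, where $z$ runs over a basis of $\bigwedge^j\lie{p}_H$ and $b_z\in\cO(H')$.
The pull-back of $\alpha(\partial_1,\ldots,\partial_j)$ is then $\sum_zb_z(h)\,m^*(1\otimes\alpha(z))$.
Hence the pull-back to $H'$ of the generalized function in the statement is the smooth function
\[
h\longmapsto\sum_{i,z}\overline{f_i(h)}\,b_z(h)\,\langle w_i(\alpha(z)),h^{-1}\cdot\phi\rangle.
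\]
Evaluate it at $h=u(y)a(y)$ and apply Proposition \ref{prop:FJ}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cocycle}]
Take a smooth projective compactification $P$ of $Y$.
Since $Y$ is affine, $P\setminus Y$ is a divisor.
Let $\sM$ be the direct image of $\sN$ under the affine open embedding $Y\times G\to P\times G$.
It is regular holonomic, and
\[
\mathbb{H}^j(P\times G,\Omega^\bullet_P\otimes\sM)=H^j\bigl(\Gamma(Y\times G,\Omega_Y^\bullet\otimes\sN)\bigr).
\]
By Lemma \ref{lem:direct}, the class of $\omega$ in this space is non-zero.

Cover $P$ by finitely many affine open sets on which the tangent bundle is trivial and the divisor is principal, and add their intersections.
Take $P_l$, $c_l$, $\eta_l$ and $\Lambda$ as in Corollary \ref{cor:detect}.
By Lemma \ref{lem:test}, there are $p\in\cO(G)$ and a $G_c$-invariant $\phi\in\cS(G)$ with $\langle\bar p\Lambda(\omega),\phi\rangle\neq0$.
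Replacing each $c_l$ by $\bar pc_l$, we may assume $p=1$.
Define a functional on $A^j(V)$ by
\[
\xi(\alpha):=\langle\Lambda(\alpha),\phi\rangle=\sum_l\int_P\eta_l\wedge\langle c_l(\alpha),\phi\rangle.
\]
It vanishes on the coboundaries, and $\xi(\omega)\neq0$.
It remains to show that each summand extends continuously to $A^j(V^\infty)$.

Fix $l$.
Let $t$ be an equation of the divisor on $P_l$, and set $Y':=P_l\cap Y$.
Apply Lemma \ref{lem:extension} to $c_l$, with $X=P_l\times G$.
We obtain $c_{l,e}\in C(\sN)(Y'\times G)$, independent of $\alpha$, such that the $l$-th summand is the value at $s=0$ of the meromorphic continuation of
\[
\sum_es^e\int_{Y'}|t|^{2s}\,\eta_l\wedge\langle c_{l,e}(\alpha),\phi\rangle.
\]
Expand the forms in a frame of the tangent bundle of $P_l$, and use Lemma \ref{lem:interior}.
For $\Re s\gg0$, each of these integrals becomes a finite sum of absolutely convergent integrals
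\[
\int_{Y'}|t(y)|^{2s}\,r(y)\,\ell\bigl(\pi(a(y)^2)\alpha(z)\bigr)\,\eta(y).
\]
Here $\eta$ is a compactly supported smooth density on $P_l$, and $r$, $\ell$, $z$, $\eta$ do not depend on $\alpha$.
By the uniqueness of meromorphic continuation, the $l$-th summand is a fixed finite sum of Laurent coefficients at $s=0$ of such integrals.
By Proposition \ref{prop:regularized}, each coefficient is a continuous function of $\alpha(z)\in V^\infty$.
This proves the proposition, and hence Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
The reductivity of $H$ is essential for Mostow's decomposition.
It writes every point of $H/K_H$ in the form $q(ua)$ to which Proposition \ref{prop:FJ} applies.
\end{remark}

\subsection{Branching laws}\label{sub:branching}

\begin{proof}[Proof of Theorem \ref{thm:branching}]
Consider the diagonal subgroup $H_\RR\simeq G'_\RR$ of $G_\RR\times G'_\RR$ and the Harish-Chandra module $E:=V\boxtimes W^\vee$.
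Set $Q:=H_0(\lie{h},K_H;E)$.
Then $\Hom_{\lie{g}',K'}(V,W)$ is the full dual $Q^*$.
Under this identification, $\Hom_{G'_\RR}(V^\infty,W^\infty)$ is the space $Q'$ of continuous $H_\RR$-invariant functionals on $E^\infty=V^\infty\widehat\otimes(W^\vee)^\infty$ (see \cite[Section 4]{Ko14}).
Thus $Q'$ is the continuous dual of $\overline{H}_0(\lie{h},K_H;E^\infty)$.

By Theorem \ref{thm:main} and the Hahn--Banach theorem, $Q'$ separates the points of $Q$.
Hence $Q'\to Q_0^*$ is surjective for every finite-dimensional subspace $Q_0\subset Q$.
This gives 2, and the bijectivity in the finite-dimensional case.

We shall show 1.
Any $K'$-homomorphism $V\to W$ maps $V_0$ into a fixed finite sum $W_0$ of $K'$-isotypic components, and $W_0$ is finite dimensional.
Take for $Q_0$ the image of $V_0\otimes W_0^*$.

Finally, suppose $\dim Q=\infty$.
Choose $x_1,x_2,\ldots\in E$ whose images in $Q$ are linearly independent, and an increasing sequence of seminorms $p_n$ defining the topology of $E^\infty$.
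Any $\xi\in Q^*$ with $\xi(x_n)>n\,p_n(x_n)$ for all $n$ is discontinuous.
This completes the proof of 3.
\end{proof}

\begin{remark}
By Theorem \ref{thm:branching}, the multiplicity one theorems of Aizenbud--Gourevitch \cite{AG09} and Sun--Zhu \cite{SZ12} for general linear, orthogonal and unitary groups hold for Harish-Chandra modules.
In the other direction, in all the situations with bounded multiplicities studied in \cite{KO13,Ki21,Ki25} where the subgroup is reductive in our sense, every algebraic intertwining operator is continuous.
\end{remark}

Let $G''_\RR$ be a second reductive subgroup of $G_\RR$ that commutes with $G'_\RR$.
For $V$ and $W$ as above, set
\[
\Theta(W):=H_0(\lie{g}',K';V\otimes W^\vee),\qquad
\Theta^\infty(W):=\overline{H}_0(\lie{g}',K';V^\infty\widehat\otimes(W^\vee)^\infty).
\]
When $V$ is an oscillator representation or a minimal representation, these are the algebraic and the smooth full theta lifts of $W$.

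\begin{corollary}\label{cor:theta}
The natural map $\Theta(W)\to\Theta^\infty(W)$ is injective with dense image.
If $\Theta(W)$ is a $(\lie{g}'',K'')$-module of finite length, then $\Theta^\infty(W)$ is its Casselman--Wallach globalization.
\end{corollary}

\begin{proof}
The injectivity is Theorem \ref{thm:main}, and the density is that of the $K$-finite vectors.
Suppose that $\Theta(W)$ has finite length.
Each $K''$-isotypic component of $\Theta(W)$ is then finite dimensional and dense in that of $\Theta^\infty(W)$, so the two are equal.
Since $\Theta^\infty(W)$ is a smooth Fr\'echet representation of moderate growth, the assertion follows from the uniqueness of the globalization.
\end{proof}

\begin{remark}
For classical dual pairs, $\Theta(W)$ has finite length by Howe \cite{Ho89}.
So Corollary \ref{cor:theta} contains the theorem of Bao--Sun \cite{BS17}, and it includes the quaternionic pairs excluded there.
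\end{remark}

\end{document}
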